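\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{times}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}{Question}

\newcommand{\eps}{\varepsilon}
\newcommand{\mfX}{\mathfrak{X}}
\newcommand{\mfF}{\mathfrak{F}}
\newcommand{\mcA}{\mathcal{A}}
\newcommand{\mcC}{\mathcal{C}}
\newcommand{\mcE}{\mathcal{E}}
\newcommand{\mcP}{\mathcal{P}}
\newcommand{\mcV}{\mathcal{V}}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\HH}{\mathsf{H}}
\newcommand{\II}{\mathsf{I}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\tr}{tr}

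\title{Sharp elementary bounds for primitive groups\\ and primitive coherent configurations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove, without the Classification of Finite Simple Groups, that every
primitive permutation group of degree $n$ and order greater than $n^{C\log n}$
is a Cameron group. This threshold is optimal up to the constant $C$. The best
published elementary thresholds were $\exp(O(n^{1/3}\log^{7/3}n))$ in general
(Sun and Wilmes, 2015) and $n^{O(\log^2 n)}$ for doubly transitive groups
(Pyber, 1993).

We also prove that a primitive coherent configuration (PCC) with $n$ vertices
and largest valency $n-1-\rho$ has at most $\exp(2(n/\rho)\log^2 n)$
automorphisms. This is the bound predicted by a 1981 conjecture of Babai. In
particular, a PCC without a dominant color has $n^{O(\log n)}$ automorphisms.
We obtain the individualization form of the conjecture when
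$\rho\le n^{1-\eps}$, and up to a factor $\log\log n$ in general.

Both results rest on entropy inequalities that follow from primitivity.
\end{abstract}

\section{Introduction}\label{sec:intro}

Let $V$ be a set of $n$ vertices. A (homogeneous) \emph{coherent configuration}
on $V$ is a coloring $c$ of $V\times V$ such that color $0$ is the diagonal,
$c(u,v)$ determines $c(v,u)$, and the number of vertices $w$ with $c(u,w)=j$
and $c(w,v)=k$ depends only on $j$, $k$ and $c(u,v)$. Its \emph{rank} is the
number of colors. It is \emph{primitive} (a PCC) if the pairs of each nonzero
color form a strongly connected digraph. The orbits of a primitive permutation
group on $V\times V$ form a PCC.

Babai~\cite{babai-cc} used PCCs to give an elementary
$\exp(O(n^{1/2}\log^2 n))$ bound on the order of a primitive group that is not
doubly transitive. In the same year, Cameron~\cite{cameron} used the
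Classification of Finite Simple Groups (CFSG) to describe all large primitive
groups. Sun and Wilmes~\cite{sw} extended the elementary theory down to order
$\exp(O(n^{1/3}\log^{7/3}n))$. In this paper we address two problems left open
by their work.

The first is whether elementary methods can reach the threshold
$n^{O(\log n)}$~\cite[Section~1.2]{sw}. Write $A_m^{(k)}$ and $S_m^{(k)}$ for
the alternating and symmetric groups acting on $k$-subsets. A \emph{Cameron
group} is a primitive group $G$ with
$(A_m^{(k)})^d\le G\le S_m^{(k)}\wr S_d$, in the product action of degree
$\binom mk^d$.

\begin{theorem}\label{thm:main-group}
There is an absolute constant $C_0$ such that every primitive permutation group
of degree $n\ge 2$ is a Cameron group or has order at most $n^{C_0\log n}$.
\end{theorem}

The statement is known through CFSG. Our contribution is a proof that uses no
part of the Classification, not even the Odd Order Theorem.

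The second problem is combinatorial. Let $n_j$ be the out-degree (valency) of
color $j$. Number the colors so that $n_1$ is largest, and put $\rho=n-1-n_1$.
Color $1$ is \emph{dominant} if $n_1\ge n/2$. We quote
\cite[Conjecture~7.4]{babai-cc} in the form given in~\cite[Section~10]{sw}; the
terminology is explained in Section~\ref{sec:intro-ir}.

\begin{conjecture}[Babai]\label{conj:babai}
Every PCC of rank at least $3$ is completely split under naive refinement by
$O((n/\rho)\log n)$ vertices, and so has at most $\exp(O((n/\rho)\log^2 n))$
automorphisms.
\end{conjecture}

Babai proved this for bounded rank. We prove the bound on automorphisms for
every rank.

\begin{theorem}\label{thm:main-pcc}
If $\mfX$ is a PCC of rank at least $3$, then
$|\Aut(\mfX)|\le\exp(2(n/\rho)\log^2 n)$.
\end{theorem}

When $\rho=\Omega(n)$, and in particular when there is no dominant color, this
replaces the bound $\exp(O(n^{1/3}\log^{7/3}n))$ of~\cite{sw} by
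$n^{O(\log n)}$. The symplectic graphs over $\mathbb F_2$ show that the latter
is optimal up to the implied constant.

\subsection{Primitive permutation groups}

The threshold in Theorem~\ref{thm:main-group} cannot be lowered except in the
constant, because $\mathrm{AGL}_d(2)$ and $\mathrm{PSL}_d(2)$ have order
$n^{\Theta(\log n)}$ in their natural actions. Using CFSG,
Mar\'oti~\cite{maroti} obtained the threshold $n^{1+\log_2 n}$ for $n>24$. We
make no attempt to compute $C_0$.

A \emph{base} of a permutation group is a set of points whose pointwise
stabilizer is trivial. The following consequences are also free of CFSG.

\begin{corollary}\label{cor:groups}
Let $G$ be a primitive group of degree $n\ge 3$.
\begin{enumerate}
\item[(a)] If $G$ is doubly transitive and does not contain $A_n$, then
$|G|\le n^{C_0\log n}$.
\item[(b)] If $G$ is not a Cameron group, then $G$ has a base of size
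$O(\log n\log\log n)$.
\end{enumerate}
\end{corollary}

Part~(a) improves the elementary bounds of Babai~\cite{babai-2t} and
Pyber~\cite{pyber}; the latter is $n^{O(\log^2 n)}$. Part~(b) is within a
factor $\log\log n$ of the bound Liebeck obtained from CFSG~\cite{liebeck}.

\subsection{Individualization and refinement}\label{sec:intro-ir}

To \emph{individualize} a vertex is to give it a vertex color of its own.
\emph{Naive refinement} repeatedly separates two vertices if, for some edge
color $j$ and some vertex color class, they have different numbers of
$j$-neighbors in that class. A set \emph{completely splits} $\mfX$ if
individualizing its members and refining separates all vertices.

\begin{theorem}\label{thm:main-ir}
Every PCC of rank at least $3$ is completely split by
$O((n/\rho)\log n\log\log n)$ vertices. If $\rho\le n^{1-\eps}$, then
$O(\eps^{-1}(n/\rho)\log n)$ vertices suffice.
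\end{theorem}

Thus we fall short of the splitting statement in Conjecture~\ref{conj:babai}
only when $\rho=n^{1-o(1)}$, and then by at most a factor $O(\log\log n)$.

\subsection{Relation to strongly regular graphs}

The symmetric PCCs of rank $3$ are the primitive strongly regular graphs.
Dbouk, Germany, Mouawad and Najem~\cite{dgmn}, and independently
Novotn\'y~\cite{novotny}, recently proved that these graphs have
$n^{O(\log n)}$ automorphisms, apart from the triangular and lattice graphs and
their complements. Their results give the order bound of
Theorem~\ref{thm:main-group} for groups acting on the non-exceptional graphs.
In higher rank, Eberhard~\cite{eberhard} constructed PCCs with
$\exp(n^{1/8})$ automorphisms that do not arise from primitive groups.
Theorem~\ref{thm:main-pcc} has no exceptions and covers these examples too.

\subsection{Notation}

Logarithms are natural unless a base is shown, and implied constants are
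absolute. We write $\HH$ for Shannon entropy and $\II$ for mutual information.
We use the chain rule, the data processing inequality and Pinsker's inequality
freely~\cite{ct}. The symbol $\bbE_x$ denotes the average over $x\in V$. A
\emph{section} of a group is a quotient of a subgroup. For a transitive group
$G\le\Sym(V)$ and any $K\le\Sym(V)$, put
\[
\lambda(G)=\frac{\log|G|}{\log n},\qquad \ell(K)=\bbE_x\log|x^K|,
\]
where $x^K$ is the orbit of $x$. By the orbit--stabilizer theorem,
\begin{equation}\label{eq:orbstab}
\bbE_x\log|K_x|=\log|K|-\ell(K).
\end{equation}

\section{Entropy and the structure of primitive groups}\label{sec:structure}

This section states our tools and indicates where their proofs come from.

Let $\mfX$ be a PCC and let $u$ be a random vertex with distribution $\pi$. Put
$h(\pi)=\bbE_x\HH(c(x,u))$. This is the information about $u$ gained by
individualizing a random vertex.

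\begin{theorem}[Entropy inequality]\label{thm:entropy}
Let $\mfX$ be a PCC of rank at least $3$, and let $\Lambda=2(n/\rho)\log n$.
Then $\HH(\pi)\le\Lambda\,h(\pi)$ for every distribution $\pi$ on $V$.
\end{theorem}

\begin{proof}[Overview of proof of Theorem~\ref{thm:entropy}]
We choose $\pi$ to maximize $\HH-\Lambda h$, and run the random walk whose
steps have the color of a random pair from $\pi$. Comparing $\pi$ with its
conditional distributions bounds each entropy increment of the walk from below.
By primitivity these lower bounds sum to more than $\log n$, which is
impossible. The comparison of an extremal distribution with its conditional
distributions is in the spirit of~\cite{ggmt}. The use of entropy increments is
familiar from random walks; see~\cite{bdky}. The details are in
Section~\ref{sec:pcc}.
\end{proof}

For a pair $(u,v)$ of color $i$, let $D(i)$ be the number of vertices $x$ with
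$c(x,u)\ne c(x,v)$. A related argument bounds this \emph{distinguishing
number}.

\begin{lemma}\label{lem:dist}
In a PCC of rank at least $3$, every color $i\ne0$ satisfies
$D(i)\ge\rho\log(n/\rho)/\log n$.
\end{lemma}

For groups there is an inequality with no loss in the constant. This is
essential, because our induction may apply it about $\log n$ times.

\begin{lemma}\label{lem:orbits}
If $G$ is primitive of degree $n\ge2$ and $K\le G$, then
$\log|K|\le\lambda(G)\,\ell(K)$. Equivalently,
\[
\log|G:K|\ge\lambda(G)\,(\log n-\ell(K)).
\]
\end{lemma}

The proof, in Section~\ref{sec:orbits}, adapts Ball's convolution argument for
Brascamp--Lieb inequalities, which Bennett and Jeong~\cite[Section~6]{bj}
applied to finite groups.

\begin{definition}
A finite group is \emph{non-alternating} if it is almost simple and its socle
is not isomorphic to an alternating group.
\end{definition}

\begin{lemma}\label{lem:support}
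There is an absolute constant $\alpha>0$ such that, in every faithful
transitive action of a non-alternating group, every nonidentity element moves
at least a fraction $\alpha$ of the points.
\end{lemma}

With CFSG, much sharper results are known~\cite{ls}. We need an elementary
proof and give one in Section~\ref{sec:support}.

\begin{proof}[Overview of proof of Lemma~\ref{lem:support}]
Starting from an element $g$ of very small support, Bochert's commutator
estimate yields a real representation in which $g-1$ has rank at most $10$.
Only finitely many angles occur between the images of $h-1$, for $h$ conjugate
to $g$. A Ramsey argument, modeled on Hoffman's treatment of graphs with
bounded least eigenvalue~\cite{hoffman}, then gives an action in which $g$
moves boundedly many points. A theorem of Jordan finishes the proof.
\end{proof}

The last tool records the alternating sections that multiple transitivity
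creates. Let $\mfF$ be the class of finite groups whose nonabelian composition
factors are all isomorphic to $A_5$. It is closed under subgroups, quotients
and extensions. So every finite group $X$ has a smallest normal subgroup
$X^{\mfF}$ with quotient in $\mfF$.

\begin{definition}
The \emph{weight} $w(X)$ is the number of nonabelian composition factors of
$X/X^{\mfF}$.
\end{definition}

\begin{lemma}\label{lem:weight}
Let $X$ be a finite group, and put $\kappa=5/\alpha$.
\begin{enumerate}
\item[(i)] If $M\trianglelefteq X$, then $w(X)\le w(M)+w(X/M)$.
\item[(ii)] If $K\le X$, then $w(K)\ge w(X)-5\log|X:K|$.
\item[(iii)] Suppose that $X\le\Sym(V)$, that every orbit has size at most $b$,
and that every nonidentity element moves at least $\alpha|V|$ points. Then
$w(X)\le\kappa\log b$.
\end{enumerate}
\end{lemma}

Part~(iii) extends Wielandt's bound~\cite{wielandt34} on a single alternating
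section of a group of large minimal degree (see also~\cite[Section~5.5]{dm}).
The proof is in Section~\ref{sec:weight}.

\section{Overview of the analysis of primitive groups}\label{sec:overview}

We quote four classical results. None of them depends on CFSG.

\begin{fact}[O'Nan--Scott; {\cite[Sections~4.3--4.6]{dm}}]\label{fact:os}
Let $P$ be primitive of degree $r\ge 2$. Its socle is $T^d$ for a simple group
$T$, and one of the following holds:
\begin{enumerate}
\item[(a)] $|T|=p$ is prime, $r=p^d$, and $P\le\mathrm{AGL}_d(p)$;
\item[(b)] $T$ is nonabelian and $|T|^d\le r^2$;
\item[(c)] $r=r_0^d$ and $T^d\le P\le P_0\wr S_d$ in the product action, where
$P_0$ is an almost simple primitive group of degree $r_0$ with socle $T$ (and
$P_0=P$ if $d=1$).
\end{enumerate}
In all cases $d\le\log_2 r$, and in cases (b) and (c) the group $P$ embeds in
$\Aut(T)\wr S_d$.
\end{fact}

Case~(b) covers regular nonabelian socles and the diagonal types. We do not use
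the finer description of regular socles, which needs the Schreier conjecture.

\begin{fact}[Jordan; {\cite[Section~3.3]{dm}}]\label{fact:jordan}
For every $R$ there is $m_0$ such that a primitive group of degree $m>m_0$
containing a nonidentity element that moves at most $R$ points contains $A_m$.
\end{fact}

\begin{fact}[{\cite[Theorems~5.2A and~5.2B]{dm}}]\label{fact:index}
For large $m$, a subgroup of $A_m$ or $S_m$ of index less than
$\frac12\binom{m}{\lfloor m/2\rfloor}$ is intransitive or contains $A_m$.
\end{fact}

\begin{fact}[Frobenius; {\cite[Chapter~14]{isaacs}}]\label{fact:frob}
In a finite group of unitary matrices, any two elements at operator-norm
distance less than $1/2$ from the identity commute.
\end{fact}

A group $T$ is generated by at most $\log_2|T|$ elements, so
\begin{equation}\label{eq:aut}
|\Aut(T)|\le|T|^{\log_2|T|}.
\end{equation}
In case~(a) of Fact~\ref{fact:os} we have $\lambda(P)\le 1+\log_2 r$. In
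case~(b), \eqref{eq:aut} gives $\log|P|\le4\log r\log_2r+d\log d$. In case~(c)
we have $\log|P|\le d\log|P_0|+d\log d$. Hence
\begin{equation}\label{eq:os}
\lambda(P)\le 8\log r\ \text{ in cases (a) and (b)},\qquad
\lambda(P)\le\lambda(P_0)+\log r\ \text{ in case (c)}.
\end{equation}
This reduces Theorem~\ref{thm:main-group} to our main technical result.

\begin{theorem}[Main]\label{thm:as}
There is an absolute constant $C$ such that every non-alternating transitive
group $G$ of degree $n$ satisfies $\lambda(G)+6w(G)\le C\log n$.
\end{theorem}

\begin{proof}[Overview of proof of Theorem~\ref{thm:as}]
Take a counterexample of least degree. If it is highly transitive, we pass to
the setwise stabilizer of five points. This lowers $\lambda$ by at most $5$ and
raises $w$ by at least $1$, giving a smaller counterexample. Otherwise, after
fixing a few points, we find an almost simple quotient of a point stabilizer
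acting on $m\le n/2$ points. The kernel turns out to have \emph{all} its orbits
of size at most $n/m$. Lemma~\ref{lem:orbits} then shows that $\lambda$ drops
by $O(1)$, and Lemma~\ref{lem:weight} shows that $w$ drops by $O(\log(n/m))$.
The decrease in $C\log n$ pays for both. The details are in
Section~\ref{sec:descent}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main-group}]
We may assume that $C$ is large. Put $C_0=C+1$, and let $G$ be primitive with
$\lambda(G)>C_0\log n$. By~\eqref{eq:os}, $G$ falls under case~(c) of
Fact~\ref{fact:os}, and $\lambda(P_0)>C\log r_0$. By Theorem~\ref{thm:as},
$T\cong A_m$ for some $m$.

Now $r_0\ge m$ and $C\log^2r_0<\log|P_0|\le m\log m$. So $m$ is large,
$P_0$ is $A_m$ or $S_m$, and $r_0<\frac12\binom{m}{\lfloor m/2\rfloor}$. A
point stabilizer of $P_0$ is maximal and does not contain $A_m$. By
Fact~\ref{fact:index}, it is the stabilizer of a $k$-subset with $k\le m/2$.
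Thus $G$ is a Cameron group.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:groups}]
The group $S_m^{(k)}\wr S_d$ in the preceding proof is doubly transitive only
when $k=d=1$, which proves~(a). By~\eqref{eq:orbstab} and
Lemma~\ref{lem:orbits}, every $K\le G$ has a point $x$ with
$\log|K_x|\le(1-1/\lambda(G))\log|K|$. So $G$ has a base of size at most
$1+\lambda(G)\log\log_2|G|$, which proves~(b).
\end{proof}

\section{Entropy in coherent configurations}\label{sec:pcc}

In this section we prove Theorem~\ref{thm:entropy} and Lemma~\ref{lem:dist},
and deduce Theorems~\ref{thm:main-pcc} and~\ref{thm:main-ir}.

Let $B_j$ be the adjacency matrix of color $j$, and let $\mcA$ be the real span
of the $B_j$. By coherence, $\mcA$ is closed under products and transposes. A
matrix lies in $\mcA$ exactly when its $(u,v)$ entry depends only on $c(u,v)$.
We write $J$ for the all-ones matrix.

\begin{proof}[Proof of Theorem~\ref{thm:entropy}]
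Suppose not, and let $\pi$ maximize the continuous function
$f=\HH-\Lambda h$. Then $f(\pi)>0$, so $\pi$ is not a point mass.

\medskip\noindent\emph{The walk.}
Put $\mu_j=\pi^TB_j\pi$ and $Q=\sum_j\mu_jB_j/n_j$. The matrix $Q$ is symmetric
and stochastic. For all $M\in\mcA$ and $u\in V$,
\begin{equation}\label{eq:trace}
\pi^TM\pi=\tfrac1n\tr(QM),\qquad M(u,u)=\tfrac1n\tr M,
\end{equation}
as one checks on the basis $B_j$. The spectral projections of $Q$ lie in
$\mcA$, and applying~\eqref{eq:trace} to them shows that $Q$ has no negative
eigenvalue. Some $j\ne0$ has $\mu_j>0$, so by primitivity the eigenvalue $1$ is
simple.

Fix an integer $t\ge0$. Draw $u$ from $\pi$, and then draw $z$ from row $u$ of
$Q^t$. Put $\II_t=\II(u;z)$. All rows of $Q^t$ have the same entropy, which we
call $\HH_t$.

\medskip\noindent\emph{Upper bound.}
Draw $u'$ from $\pi$, independently of $(u,z)$. By~\eqref{eq:trace},
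\[
\Pr[c(u',z)=j]=\pi^TB_jQ^t\pi=\tfrac1n\tr(B_jQ^{t+1}).
\]
This is the mass that a row of $Q^{t+1}$ gives to color $j$, and the row is
uniform within each color. Therefore
\[
\HH(z)=\HH(z\mid u')\le\HH(c(u',z))+\bbE\log n_{c(u',z)}=\HH_{t+1}.
\]
So $\II_t\le\HH_{t+1}-\HH_t$, and
\begin{equation}\label{eq:upper}
\sum_{t\ge0}\II_t\le\log n.
\end{equation}

\medskip\noindent\emph{Lower bound.}
For each value of $z$, the conditional distribution $\pi_z$ of $u$ satisfies
$f(\pi_z)\le f(\pi)$. Averaging over $z$ and rearranging gives
\[
\II_t\ge\Lambda\,\bbE_x\II(c(x,u);z).
\]
Let $q_x(u)$ be the distribution of $c(x,z)$ given $u$. Its $j$th entry is
$(B_jQ^t)(x,u)$, which depends only on $c(x,u)$. Let $\bar q_x$ be the mean of
$q_x(u)$ under $\pi$. Then
\[
\II(c(x,u);z)\ge\II(c(x,u);c(x,z))=\II(u;c(x,z))
\ge\bbE_{u\sim\pi}\|q_x(u)-\bar q_x\|_2^2.
\]
The last step is Pinsker's inequality, together with
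$\|y\|_1^2\ge2\|y\|_2^2$ for vectors $y$ with sum zero.

Put $W=\frac1n\sum_jB_j^TB_j$ and $W_t=Q^tWQ^t$. By~\eqref{eq:trace},
\[
\bbE_x\bbE_{u\sim\pi}\|q_x(u)-\bar q_x\|_2^2
=\sum_u\pi(u)W_t(u,u)-\pi^TW_t\pi=\tfrac1n\tr\bigl((I-Q)Q^{2t}W\bigr).
\]
For $0\le s<1$ we have $\sum_t(1-s)s^{2t}\ge1/2$. Since $W$ is positive
semidefinite,
\[
\sum_{t\ge0}\II_t\ge\frac{\Lambda}{2n}\tr\Bigl(\bigl(I-\tfrac1nJ\bigr)W\Bigr)
=\frac\Lambda2\Bigl(1-\sum_j\frac{n_j^2}{n^2}\Bigr)
\ge\frac\Lambda2\cdot\frac{\rho+1}{n}>\log n.
\]
This contradicts~\eqref{eq:upper}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:dist}]
Put $L=(B_i+B_i^T)/(2n_i)-I$. For real $t>0$, the matrix $e^{tL}\in\mcA$ is
symmetric and stochastic, with positive entries. Let $p(u)$ be its row $u$, and
let $q_x(u)$ be the distribution of $c(x,z)$ for $z$ drawn from $p(u)$. Put
$F(t)=\bbE_u\HH(p(u))$ and $F_1(t)=\bbE_x\bbE_u\HH(q_x(u))$.

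Let $(u,v)$ be a uniformly random pair of color $i$. A positive function
$\varphi$ on $V$ evolving by $\partial_t\varphi=L\varphi$ satisfies
\[
\frac{d}{dt}\,\bbE_u[-\varphi(u)\log\varphi(u)]
=\tfrac12\,\bbE_{(u,v)}(\varphi(u)-\varphi(v))\log\frac{\varphi(u)}{\varphi(v)}.
\]
This applies to each coordinate of $p$ and of $q_x$. Writing
$\Delta(y,y')=\sum_k(y_k-y'_k)\log(y_k/y'_k)$ for the symmetrized relative
entropy, we get
\[
F'=\tfrac12\,\bbE_{(u,v)}\Delta(p(u),p(v)),\qquad
F_1'=\tfrac12\,\bbE_{(u,v)}\bbE_x\Delta(q_x(u),q_x(v)).
\]
If $c(x,u)=c(x,v)$, then $q_x(u)=q_x(v)$. For the other $D(i)$ vertices $x$,
data processing gives $\Delta(q_x(u),q_x(v))\le\Delta(p(u),p(v))$. Hence
$F_1'\le(D(i)/n)F'$.

Both functions tend to $0$ as $t\to0$, and $e^{tL}\to J/n$ as $t\to\infty$.
Integrating,
\[
\frac{D(i)}n\log n\ge\sum_j\frac{n_j}n\log\frac n{n_j}
\ge\frac\rho n\log\frac n\rho.\qedhere
\]
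\end{proof}

For a partition $\mcP$ of $V$, let $\ell(\mcP)$ be the average, over $u\in V$,
of the logarithm of the size of the cell containing $u$. Let $\mcP_x$ be
obtained by splitting each cell according to $c(x,\cdot)$. Applying
Theorem~\ref{thm:entropy} to the uniform distribution on each cell gives
\begin{equation}\label{eq:drop}
\bbE_x\bigl[\ell(\mcP)-\ell(\mcP_x)\bigr]\ge\ell(\mcP)/\Lambda.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:main-pcc}]
If $K\le\Aut(\mfX)$ has orbit partition $\mcP$, then the orbits of $K_x$ refine
$\mcP_x$. Let $K_t$ be the pointwise stabilizer in $\Aut(\mfX)$ of $t$
independent uniformly random vertices. By~\eqref{eq:drop},
$\bbE\,\ell(K_t)\le(1-1/\Lambda)^t\log n$. Almost surely $K_t$ is eventually
trivial, so~\eqref{eq:orbstab} gives
\[
\log|\Aut(\mfX)|=\sum_{t\ge0}\bbE\,\ell(K_t)\le\Lambda\log n.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main-ir}]
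Let $\mcP$ be stable under refinement, and suppose that a fraction $\eta>0$ of
the vertices lie in cells of size at least $2$. Then $\ell(\mcP)\ge\eta\log2$.
If $\{x\}$ is a cell, then $\mcP_x=\mcP$ by stability. So by~\eqref{eq:drop},
individualizing a suitable vertex lowers $\ell$ by at least
\[
\frac{\ell(\mcP)}{\eta\Lambda}\ge\frac{\max\{\ell(\mcP),\log2\}}{\Lambda}.
\]
After $\lceil\Lambda\log\log_2n\rceil$ such steps we have $\ell\le\log2$. After
at most $\lceil\Lambda\rceil$ more we have $\ell=0$.

If $\rho\le n^{1-\eps}$, then $D(i)\ge\eps\rho$ for all $i\ne0$ by
Lemma~\ref{lem:dist}. As in~\cite{babai-cc}, a union bound shows that
$\lceil2n\log n/(\eps\rho)\rceil$ random vertices distinguish all pairs with
positive probability.
\end{proof}

\section{Orbits of subgroups}\label{sec:orbits}

\begin{proof}[Proof of Lemma~\ref{lem:orbits}]
For a random element $X$ of $G$, put
\[
f(X)=\HH(X)-\lambda(G)\,\bbE_x\HH(x^X).
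\]
Let $f^*$ be the maximum of $f$ over all distributions. If $X$ is uniform on
$K$, then $f(X)=\log|K|-\lambda(G)\ell(K)$. So it suffices to show that
$f^*\le0$.

Let $X$ and $Y$ be independent. Then
$\HH(X)+\HH(Y)=\HH(XY)+\HH(X\mid XY)$. Since $x^X$ is uniform when $x$ is
uniform,
\begin{align*}
\bbE_x\HH(x^X)+\bbE_x\HH(x^Y)&=\bbE_x\HH(x^X,x^{XY})\\
&\ge\bbE_x\HH(x^{XY})+\bbE_x\HH(x^X\mid XY).
\end{align*}
Each conditional distribution of $X$ has $f$-value at most $f^*$. Hence
$f(X)+f(Y)\le f(XY)+f^*$, and a product of independent maximizers is a
maximizer. Also $f(aXb)=f(X)$ for all $a,b\in G$.

Suppose $f^*>0$. After a translation, there is a nonconstant maximizer $X$
whose support contains $1$. Let $Y$ be a product of independent copies of all
the conjugates $g^{-1}Xg$. The support of $Y$ contains $1$ and generates a
nontrivial normal subgroup $N$. So the convolution powers of $Y$ converge to
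the uniform distribution on $N$, which is therefore a maximizer. Since $G$ is
primitive, $N$ is transitive. Thus $f^*=\log|N|-\lambda(G)\log n\le0$, a
contradiction.
\end{proof}

\section{Elements of small support}\label{sec:support}

In this section we prove Lemma~\ref{lem:support}. Let $G$ be a transitive
almost simple group with socle $T$, and let $1\ne g\in G$. Some commutator
$[g,y]$ with $y\in T$ is a nonidentity element of $T$, and it moves at most
twice as many points as $g$. Moreover, $T$ has no fixed point. So it suffices
to treat nontrivial transitive actions of $T$.

Fix a nonabelian simple group $T$. Let $\sigma$ be the least fraction of points
moved by a nonidentity element, over \emph{all} nontrivial transitive actions
of $T$. Let $g$ attain this minimum on a set $V$, and let $\mcC$ be the
conjugacy class of $g$. We assume that $\sigma$ is below a small absolute
constant and show that $T$ is alternating.

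\subsection{A representation of bounded rank}

\begin{lemma}\label{lem:rank}
There is a faithful irreducible real orthogonal $T$-module $U$ such that
$r=\dim(g-1)U$ satisfies $r\le\sigma\dim U\le10$.
\end{lemma}

\begin{proof}
Let $Z_h$ be the set of points moved by $h\in\mcC$, and put $s=\sigma|V|$. The
commutator $[h,h']$ moves at most $3|Z_h\cap Z_{h'}|$ points. Hence
noncommuting $h,h'\in\mcC$ satisfy $|Z_h\cap Z_{h'}|\ge s/3$. The definition of
$\sigma$, applied to conjugation on $\mcC$, shows that at least a fraction
$\sigma$ of all pairs $(h,h')$ do not commute.

The matrix $B=s^{-1}\bbE_{h\in\mcC}\one_{Z_h}\one_{Z_h}^T$ is positive
semidefinite and commutes with $T$. It satisfies $\tr B=1$, $B\one=\sigma\one$,
and
\[
\tr B^2=\bbE_{h,h'}\bigl(|Z_h\cap Z_{h'}|/s\bigr)^2\ge\sigma/9.
\]
Its largest eigenvalue on $\one^\perp$ is therefore at least
$\sigma/9-\sigma^2\ge\sigma/10$, and the corresponding eigenspace has dimension
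at most $10/\sigma$. Let $U$ be an irreducible submodule of this eigenspace.
It is nontrivial, since $U\perp\one$, and so it is faithful.

By transitivity, every diagonal entry of the orthogonal projection onto $U$
equals $\dim U/|V|$. The diagonal entries of the projection onto $(g-1)U$ are
no larger, and they vanish outside $Z_g$. Taking the trace gives
$r\le\sigma\dim U$.
\end{proof}

Let $\Pi_h$ be the orthogonal projection of $U$ onto $(h-1)U$. We use the trace
inner product on symmetric operators, and put
$t(h,h')=\langle\Pi_h,\Pi_{h'}\rangle\in[0,r]$. If $t(h,h')=0$, then the two
subspaces are orthogonal, and $h$ commutes with $h'$. By irreducibility
$\bbE_h\Pi_h$ is scalar, so for each $h'\in\mcC$,
\begin{equation}\label{eq:average}
\bbE_{h\in\mcC}\,t(h,h')=r^2/\dim U\le10\sigma.
\end{equation}

\begin{lemma}\label{lem:values}
The values of $t$ lie in a finite set $\mcV$ that does not depend on $T$.
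\end{lemma}

\begin{proof}
By Fact~\ref{fact:frob}, the elements of $T$ at distance less than $1/2$ from
the identity generate an abelian normal subgroup. So distinct elements of $T$
are at distance at least $1/2$. The group $\langle h,h'\rangle$ preserves
$(h-1)U+(h'-1)U$, which has dimension at most $20$, and acts trivially on its
orthogonal complement. By compactness of $O(20)$, this group has bounded order.
There are finitely many groups of bounded order, each with finitely many
representations of dimension at most $20$. Since $I-\Pi_h$ is the average of
the powers of $h$, only finitely many values of $t(h,h')$ arise.
\end{proof}

We take $0,1\in\mcV$, and let $\gamma$ be the least distance between two
elements of $\mcV$.

\subsection{An action with bounded support}

Call $A\subseteq\mcC$ a \emph{sunflower of value $v$} if $t(h,h')=v$ for all
distinct $h,h'\in A$. Let $A$ be a sunflower of size $L$, where $L$ is large in
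terms of $\gamma$, and let $\Pi_A$ be the average of $\Pi_h$ over $h\in A$. The
operators $\Pi_h-\Pi_A$ have Gram matrix $(r-v)(I-J/L)$. Hence
\begin{equation}\label{eq:bessel}
\sum_{h\in A}\langle Y,\Pi_h-\Pi_A\rangle^2\le100
\qquad\text{whenever }\langle Y,Y\rangle\le10.
\end{equation}
Taking $Y=\Pi_x$ with $x\in\mcC$ shows that $\langle\Pi_x,\Pi_A\rangle$ is
within $10/\sqrt L$ of a unique element $\tau_A(x)$ of $\mcV$, and that
\begin{equation}\label{eq:type}
t(x,h)=\tau_A(x)\quad\text{for all but at most $400/\gamma^2$ elements }h\in A.
\end{equation}
We call the function $\tau_A:\mcC\to\mcV$ the \emph{type} of $A$. The group $T$
acts on types by conjugation.

\begin{lemma}\label{lem:cross}
Let $A,A'$ be sunflowers of size $L$ and value $v$, with
$\tau_A\ne\tau_{A'}$. For independent uniform $h\in A$ and $h'\in A'$, we have
$t(h,h')<v$ with probability at least $1-1600/(\gamma^2L)$.
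\end{lemma}

\begin{proof}
We have
\[
t(h,h')-\langle\Pi_A,\Pi_{A'}\rangle
=\langle\Pi_{h'},\Pi_h-\Pi_A\rangle+\langle\Pi_A,\Pi_{h'}-\Pi_{A'}\rangle.
\]
By~\eqref{eq:bessel}, this has mean square at most $400/L$. So some
$v'\in\mcV$ is within $20/\sqrt L$ of $\langle\Pi_A,\Pi_{A'}\rangle$, and
$t(h,h')=v'$ with the stated probability. Both $\Pi_A$ and $\Pi_{A'}$ have
squared norm $v+(r-v)/L$. If $v'\ge v$, then
$\|\Pi_A-\Pi_{A'}\|^2\le60/\sqrt L$. For large $L$ this forces
$\tau_A=\tau_{A'}$. Hence $v'<v$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:support}]
For $k\ge2$, let $v(k)$ be the least positive value of a sunflower of size $k$,
with $v(k)=\infty$ if there is none. This function is nondecreasing. Let $R(k)$
be a Ramsey number such that every $\mcV$-coloring of the pairs of an
$R(k)$-set has a monochromatic subset of size greater than
$\max\{k,10/\gamma\}$. Fix a function $L(k)>k$ that is large enough in terms of
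$R(k)$ and $\gamma$.

Along the sequence $2,L(2),L(L(2)),\dots$, the function $v$ repeats a value
within $|\mcV|$ steps. So there is $k$, bounded by an absolute constant, with
$v(k)=v(L(k))$. Write $v$, $R$ and $L$ for $v(k)$, $R(k)$ and $L(k)$. We claim:
\begin{quote}
$(*)$ There are no distinct $h_1,\dots,h_R\in\mcC$ with $t(g,h_i)>0$ for all
$i$ and $t(h_i,h_j)<v$ for all $i\ne j$.
\end{quote}
Otherwise these elements would contain a sunflower of size greater than
$\max\{k,10/\gamma\}$ and value less than $v$. Its value must be $0$, by the
definition of $v$. Its projections are then mutually orthogonal, so the sum of
$t(g,h)$ over its members is at most $r\le10$. But each term is at least
$\gamma$. This proves $(*)$.

We now find a nontrivial transitive action in which $g$ moves fewer than $R$
points. If $v=\infty$, then by $(*)$ conjugation on $\mcC$ is such an action.

If $v<\infty$, take a sunflower $A$ of size $L$ and value $v$, and let $O$ be
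the orbit of $\tau_A$. The function $\tau_A$ equals $v\ge\gamma$ on $A$.
By~\eqref{eq:average}, its average over $\mcC$ is at most
$10\sigma+10/\sqrt L<\gamma$. So it is not constant, and $|O|>1$.

Fewer than $R$ types $\tau\in O$ have $\tau(g)>0$. Indeed, given $R$ such
types, choose a conjugate of $A$ of each type, and a random element of each of
these sunflowers. By~\eqref{eq:type} and Lemma~\ref{lem:cross}, the chosen
elements violate $(*)$ with positive probability. They are then distinct
because $t(h,h)=r\ge v$.

If instead $A'$ is a conjugate of $A$ with $\tau_{A'}(g)=0$, then $g$ commutes
with all but $400/\gamma^2$ elements of $A'$. So $A'$ and $A'^g$ share all but
that many elements, and by~\eqref{eq:type} they have the same type. Thus $g$
moves fewer than $R$ points of $O$.

In either case, pass to a system of maximal blocks. Then $T$ is a primitive
group of some degree $m$ in which $g$ moves fewer than $R$ points. Here $R$ is
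bounded by an absolute constant, while $m!\ge|T|\ge|V|\ge1/\sigma$. For small
$\sigma$, Fact~\ref{fact:jordan} gives $T\cong A_m$.
\end{proof}

\section{Subnormal subgroups and weight}\label{sec:weight}

In this section we prove Lemma~\ref{lem:weight}. The next lemma, and the count
that follows it, go back to Wielandt~\cite{wielandt39}.

\begin{lemma}\label{lem:E}
Let $N\trianglelefteq X$ with $X/N$ almost simple. Among the subnormal
subgroups of $X$ not contained in $N$ there is a smallest one, $E=E(X,N)$. It
is perfect and normal in $X$, and $EN/N$ is the socle of $X/N$. If
$E\le K\le X$, then $K/(K\cap N)$ is almost simple and $E(K,K\cap N)=E$.
\end{lemma}

\begin{proof}
If a normal subgroup is not contained in $N$, then its image contains the socle
of $X/N$. The same then holds for the commutator of two such subgroups, and so
for their intersection. Hence there is a smallest such normal subgroup $E$. It
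is perfect, and its image is the socle.

Let $F\not\le N$ be a proper subnormal subgroup of $X$. Then $F$ is subnormal
in a proper normal subgroup $X_1$. By induction on the order, $F$ contains
$E(X_1,X_1\cap N)$. This subgroup is normal in $X$ by its uniqueness, so it
contains $E$.

Finally, if $E\le K$, then the image of $K$ contains the socle. The subgroup
$E(K,K\cap N)$ is normal in $E$ and hence subnormal in $X$, so it equals $E$.
\end{proof}

Let $\mcE(X)$ be the set of perfect subnormal subgroups of $X$ that have
exactly one maximal normal subgroup. Then
\begin{equation}\label{eq:count}
|\mcE(X)|=w(X)\qquad\text{for }X\in\mfF.
\end{equation}
To see this, let $N$ be a maximal normal subgroup of $X$. The members of
$\mcE(X)$ contained in $N$ are those of $\mcE(N)$. If $X/N$ is abelian, there
are no others. Otherwise $E=E(X,N)$ belongs to $\mcE(X)$, because its proper
normal subgroups lie in $N$. Any $F\in\mcE(X)$ not contained in $N$ has
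$F\cap N$ as its unique maximal normal subgroup, and has $E$ as a normal
subgroup, so $F=E$. Now~\eqref{eq:count} follows by induction.

\begin{lemma}\label{lem:few}
If $X\in\mfF$ and $K\le X$, then $|\mcE(X)\setminus\mcE(K)|\le5\log|X:K|$.
\end{lemma}

\begin{proof}
By using a chain of subgroups, we may assume that $K$ is maximal, of index $r$.
Let $N$ be its core and put $P=X/N$. We have
$\mcE(N)\subseteq\mcE(X)\cap\mcE(K)$. By~\eqref{eq:count}, it suffices to show
that $w(P)\le5\log r$. Write $\nu_q$ for the $q$-adic valuation, and note that
$w(P)\le\nu_q(|P|)$ for $q=3$ and $q=5$.

If $P\le\mathrm{AGL}_d(p)$ with $r=p^d$, choose $q\in\{3,5\}$ different from
$p$. Then $q$ divides $p^4-1$, so
$\nu_q(p^i-1)\le\nu_q(p^{4i}-1)=\nu_q(p^4-1)+\nu_q(i)$. Summing over $i\le d$
gives $w(P)\le4d\log_3p+d/2\le5\log r$.

Otherwise, by Fact~\ref{fact:os}, $P$ embeds in $S_5\wr S_d$ with
$d\le\log_2r$. Then $w(P)\le\nu_5(|P|)\le5d/4\le5\log r$.
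\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:weight}]
Put $R=X^{\mfF}$. The groups $MR/R$ and $X/MR$ lie in $\mfF$ and are quotients
of $M$ and $X/M$, respectively. This gives~(i). For~(ii), apply
Lemma~\ref{lem:few} and~\eqref{eq:count} to $KR/R\le X/R$.

For~(iii), let $Y\le X$ be minimal subject to $YR=X$. Then $Y\cap R$ lies in
the Frattini subgroup of $Y$, so it is nilpotent. Hence $Y\in\mfF$ and
$|\mcE(Y)|=w(X)$. By Lemma~\ref{lem:few}, applied to point stabilizers in $Y$,
each point is moved by at most $5\log b$ members of $\mcE(Y)$. Each member
moves at least $\alpha|V|$ points. So $\alpha w(X)\le5\log b$.
\end{proof}

\section{Descent}\label{sec:descent}

In this section we prove Theorem~\ref{thm:as}. Fix $C$ large in terms of
$\alpha$. We say that $n$ is \emph{admissible} if the conclusion of
Theorem~\ref{thm:as} holds, with this $C$, in all degrees less than $n$.

\subsection{Large sections}

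\begin{lemma}\label{lem:sections}
Let $G$ be a non-alternating transitive group of admissible degree $n$. Let $P$
be a primitive group of degree $r<n$ that is a section of $G$. If
$\lambda(P)\ge0.9\,C\log n$, then $P$ is non-alternating and $r\ge n^{0.9}$.
\end{lemma}

\begin{proof}
By~\eqref{eq:os}, $P$ falls under case~(c) of Fact~\ref{fact:os}, and
$\lambda(P_0)\ge(0.9\,C-1)\log n$. Suppose that $P_0$ has socle $A_m$. Then a
subgroup of $G$ has the quotient $A_5^{\lfloor m/5\rfloor}$. By
Lemmas~\ref{lem:support} and~\ref{lem:weight}(iii),
$\lfloor m/5\rfloor\le\kappa\log n$. But $|P_0|\le m^m$ and $r_0\ge m$, so
$\lambda(P_0)\le m$. This is impossible for large $C$.

So $P_0$ is non-alternating, and admissibility gives
$\lambda(P_0)\le C\log r_0=(C/d)\log r$. Hence $d=1$ and $r\ge n^{0.9}$.
\end{proof}

If $N$ is a normal subgroup of a group acting on $\Gamma$, we write $\Gamma/N$
for the set of $N$-orbits.

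\begin{lemma}\label{lem:level}
Let $K/N$ be almost simple and put $E=E(K,N)$. Suppose that $K$ acts
transitively on $\Gamma$ and that $E$ acts nontrivially. Let $y\in\Gamma$. Then
there are subgroups $K_y\le K_2<K_1\le K$ such that $E\le K_1$, the subgroup
$K_2$ is maximal in $K_1$, and the core $N_1$ of $K_2$ in $K_1$ lies in $N$. If
moreover $N_1=K_1\cap N$, then $E$ acts nontrivially on $\Gamma/N$.
\end{lemma}

Note that $K_1/N_1$ is then a primitive group of degree at most
$|\Gamma|/|K:K_1|$ and order at least $|K/N|/|K:K_1|$.

\begin{proof}
Since $E$ is normal, it fixes no point of $\Gamma$. In an unrefinable chain of
subgroups descending from $K$ to $K_y$, let $K_1$ be the last member containing
$E$ and let $K_2$ be the next. Then $N_1$ is normal in $K_1$ and does not
contain $E=E(K_1,K_1\cap N)$, so $N_1\le N$.

Suppose that $N_1=K_1\cap N$ and that $E$ acts trivially on $\Gamma/N$. Then
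$E\le K_1\cap K_yN=K_y(K_1\cap N)\le K_2$, a contradiction.
\end{proof}

\subsection{Halving the degree}

\begin{lemma}\label{lem:descent}
Let $G\le\Sym(V)$ be a non-alternating primitive group of admissible degree
$n$, with $\lambda(G)\ge0.99\,C\log n$. Suppose that $G_x$ is intransitive or
imprimitive on $V\setminus\{x\}$. Then there is a non-alternating transitive
group $A$ of some degree $m\le n/2$ with
\[
\lambda(A)\ge\lambda(G)-2,\qquad w(A)\ge w(G)-\kappa\log(n/m).
\]
\end{lemma}

\begin{proof}
Write $\lambda=\lambda(G)$. Lemma~\ref{lem:orbits}, applied to $G_x$, gives
$\ell(G_x)\ge\log n-2/C$. So $G_x$ has an orbit $V_0$ of size at least
$(1-2/C)n$. By Lemma~\ref{lem:support}, $G_x$ is faithful on $V_0$.

Choose a system of maximal blocks for $G_x$ on $V_0$; these are singletons if
the action is primitive. Let $r\ge2$ be the number of blocks, let $M$ be the
kernel of the action on them, and put $A=G_x/M$. The orbits of $M$ on $V_0$
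have size at most $n/r$, so $\ell(M)\le\log n-0.99\log r$. By
Lemma~\ref{lem:orbits},
\[
\frac{\log|A|}{\log r}\ge0.99\,\lambda-\frac{\log n}{\log r}\ge0.97\,C\log n.
\]
By Lemma~\ref{lem:sections}, $A$ is non-alternating. Admissibility now gives
$r\ge n^{0.97}$. Therefore the blocks have size at most $n^{0.03}$, and
\begin{equation}\label{eq:Alarge}
\log|A|\ge0.94\,C\log^2n.
\end{equation}
By~\eqref{eq:aut}, the socle $S$ of $A$ satisfies $|S|>n$. Also,
by~\eqref{eq:Alarge}, Lemma~\ref{lem:sections} applies to every primitive
section of $G$ of degree less than $n$ and order at least $|A|/n^3$.

Put $E=E(G_x,M)$. For $y=x^g$, put $M(y)=M^g$ and $E(y)=E^g$. These are
well-defined normal subgroups of $G_y$. The next three claims will show that
$M$ has small orbits outside $V_0$ as well. By conjugation, each holds at every
point once it holds at $x$.

\medskip\noindent\textbf{Claim 1.}
\emph{If $N\trianglelefteq K\le G_x$ and $K/N$ is almost simple of order at
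least $|A|/n$, then $K\cap M\le N$.}

Suppose not. Then $E'=E(K,N)$ lies in $M$. Since $M$ is faithful on $V_0$, the
group $E'$ acts nontrivially on some block $B$. The setwise stabilizer $L$ of
$B$ in $K$ contains $E'$ and has index at most $n$. Apply
Lemma~\ref{lem:level} to $L/(L\cap N)$ and an orbit of $L$ in $B$ on which $E'$
acts nontrivially. This gives a primitive section of degree at most $n^{0.03}$
and order at least $|A|/n^3$, contrary to Lemma~\ref{lem:sections}.

\medskip\noindent\textbf{Claim 2.}
\emph{If $E$ acts nontrivially on an orbit $\Gamma$ of $G_x$, then it acts
nontrivially on $\Gamma/M$.}

Apply Lemma~\ref{lem:level} to $G_x/M$ and $\Gamma$. The primitive group
$K_1/N_1$ has degree less than $n$ and order at least $|A|/n$. So it is almost
simple, by Lemma~\ref{lem:sections}. Claim~1 gives $N_1=K_1\cap M$, and the
last assertion of Lemma~\ref{lem:level} applies.

\medskip\noindent\textbf{Claim 3.}
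\emph{The group $E$ fixes no point other than $x$.}

We use the classical device of finding a subgroup normalized by two point
stabilizers. Suppose that $E$ fixes $y\ne x$, and put $K=G_x\cap G_y$. By
Lemma~\ref{lem:E}, $K/(K\cap M)$ is almost simple and $E=E(K,K\cap M)$. This
quotient has order at least $|A|/n$. So Claim~1, applied at $y$, gives
\begin{equation}\label{eq:kernels}
K\cap M(y)\le M.
\end{equation}

The normal subgroup $K\cap E(y)M(y)$ of $K$ has index at most
$|A|/|S|<|A|/n$. So it is not contained in $M$, and hence it contains $E$.
By~\eqref{eq:kernels}, the image of $E$ in $E(y)M(y)/M(y)\cong S$ has order at
least $|E:E\cap M|=|S|$. Therefore
\[
E\,M(y)=E(y)M(y).
\]

Let $\Gamma$ be the orbit of $x$ under $G_y$. Since $E$ fixes $x$, the last
equation shows that $E(y)$ fixes a point of $\Gamma/M(y)$. Being normal in
$G_y$, it acts trivially on $\Gamma/M(y)$. By Claim~2 it acts trivially on
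$\Gamma$, so $E(y)\le K$.

Thus $E(y)=E(K,K\cap M(y))$. Since $E$ is normal in $K$ and is not contained in
$M(y)$, we get $E(y)\le E$. The two groups have the same order, so they are
equal. Hence $E$ is normalized by $G_x$ and $G_y$. These are distinct maximal
subgroups, because $G$ is primitive and not regular. So $E$ is a nontrivial
normal subgroup of $G$ that fixes $x$, which is impossible. This proves
Claim~3.

\medskip
Let $\Gamma\ne\{x\}$ be an orbit of $G_x$. By Claims~2 and~3, the socle of $A$
acts nontrivially on $\Gamma/M$. So $A$ is faithful and transitive on
$\Gamma/M$. Let $m$ be the least of $r$ and all the numbers $|\Gamma/M|$, and
regard $A$ as a transitive group of degree $m$.

We have $m\le n/2$. Indeed, if $G_x$ is intransitive on $V\setminus\{x\}$, then
some $\Gamma$ has size at most $n/2$. Otherwise it is imprimitive, and
$r\le n/2$. By admissibility and~\eqref{eq:Alarge}, we also have
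$m\ge\sqrt n$.

The orbits of $M$ within one $\Gamma$ have equal size, so every orbit of $M$ on
$V$ has size at most $n/m$. Lemma~\ref{lem:orbits} now gives
\[
\log|A|+\log n=\log|G:M|\ge\lambda\log m,
\]
and so $\lambda(A)\ge\lambda-2$.

Finally, $G^{\mfF}$ is nontrivial and hence transitive, so $w(G_x)\ge w(G)$. By
Lemmas~\ref{lem:support} and~\ref{lem:weight}(iii), $w(M)\le\kappa\log(n/m)$.
The bound on $w(A)$ follows from Lemma~\ref{lem:weight}(i).
\end{proof}

\subsection{The induction}

\begin{proof}[Proof of Theorem~\ref{thm:as}]
Let $G\le\Sym(V)$ be a counterexample of least degree $n$, with socle $T$. Then
$n$ and all smaller degrees are admissible. Write $\lambda=\lambda(G)$. By
Lemmas~\ref{lem:support} and~\ref{lem:weight}(iii), $w(G)\le\kappa\log n$.
Hence
\begin{equation}\label{eq:lambda}
\lambda-5\ge0.99\,C\log n.
\end{equation}
Since $n\ge\lambda$, we have $\alpha n>5$. By~\eqref{eq:aut}, we have
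$|T|>n^5$.

\medskip\noindent\emph{The group $G$ is primitive.}
Otherwise, Lemma~\ref{lem:level} with $K=G$ and $N=1$ gives a subgroup
$K_1\ge T$ with a faithful primitive action of degree $r<n$, where
$|G:K_1|\le n/r$. In this action $\lambda(K_1)\ge\lambda$, since
$\log|K_1|\ge\lambda\log n-\log(n/r)\ge\lambda\log r$. By
Lemma~\ref{lem:weight}(ii),
\[
\lambda(K_1)+6w(K_1)>C\log n-30\log(n/r)\ge C\log r.
\]
This contradicts the minimality of $n$.

\medskip
Choose distinct points $x_1,\dots,x_5$. Let $G_i$ be the pointwise stabilizer
of $x_1,\dots,x_i$, acting on the other $n-i$ points. Let $j\le5$ be the
largest integer such that $G_0,\dots,G_j$ are all primitive. Put
$R=G^{\mfF}$, which contains $T$. For $i\le j$, the normal subgroup $R\cap G_i$
of $G_i$ is nontrivial because $|T|>n^5$, and so it is transitive. Thus $R$ is
$(j+1)$-transitive.

\medskip\noindent\emph{Case $j=5$.}
Let $K$ be the setwise stabilizer of $\{x_1,\dots,x_5\}$. On the other $n-5$
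points, $K$ is primitive, and it is faithful because $\alpha n>5$. We have
$\lambda(K)\ge\lambda-5$. By~\eqref{eq:lambda} and Lemma~\ref{lem:sections},
$K$ is non-alternating. Since $R$ is $5$-transitive,
\[
K/(K\cap R)\cong G/R,\qquad (K\cap R)/(G_5\cap R)\cong S_5.
\]
So $K/(G_5\cap R)$ lies in $\mfF$, and $w(K)\ge w(G)+1$. Hence $K$ is a
counterexample of degree $n-5$, a contradiction.

\medskip\noindent\emph{Case $j\le4$.}
The group $G_j$ has degree $n'=n-j$ and satisfies
$\lambda(G_j)\ge\lambda-4$. It is non-alternating, by
Lemma~\ref{lem:sections} if $j>0$. Since $G_jR=G$, we have $w(G_j)\ge w(G)$.
By~\eqref{eq:lambda} and the choice of $j$, Lemma~\ref{lem:descent} applies to
$G_j$. It gives a non-alternating transitive group $A$ of degree $m\le n'/2$
with
\begin{align*}
\lambda(A)+6w(A)&>C\log n'-6-6\kappa\log(n'/m)\\
&\ge C\log m+(C-6\kappa)\log2-6>C\log m.
\end{align*}
This again contradicts the minimality of $n$.
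\end{proof}

\section{Conclusion}\label{sec:conclusion}

We have given an elementary classification of the primitive groups of order
greater than $n^{C_0\log n}$, and proved the bound on automorphisms of PCCs
predicted by Conjecture~\ref{conj:babai}.

For groups, lowering the threshold to $n^{o(\log n)}$ would require recognizing
the classical groups over small fields, which our argument never identifies.
For PCCs, two questions remain. The factor $\log\log n$ in
Theorem~\ref{thm:main-ir} arises because~\eqref{eq:drop} guarantees only
geometric decay of the entropy.

\begin{question}
Is every PCC without a dominant color completely split by $O(\log n)$ vertices?
\end{question}

By Theorem~\ref{thm:main-pcc}, a PCC with $n^{\omega(\log n)}$ automorphisms
has a color of density $1-o(1)$. Our treatment of that range uses a primitive
group and does not apply to general PCCs.

\begin{question}
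Does every PCC other than the Cameron sandwiches of~\cite{eberhard} have
$n^{O(\log n)}$ automorphisms?
\end{question}

The answer is positive for strongly regular graphs~\cite{dgmn,novotny}, and for
$\rho=\Omega(n)$ by Theorem~\ref{thm:main-pcc}.

\end{document}
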